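\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\bdd}{\partial}
\newcommand{\eee}{\epsilon}
\newcommand{\Rrr}{\mathbb{R}}
\newcommand{\pg}[1]{\langle #1\rangle}

\begin{document}

\title{A linear bound for common perturbations of bridge spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{JT} Johnson and Tomova show that two bridge spheres of a knot may become isotopic only after the number of bridges has grown by a definite proportion. In this paper we show that nothing worse can happen: there is a universal constant $C$ such that any two bridge spheres of a link in $S^3$, with $p$ and $q$ bridges, have a common perturbation with at most $C(p+q)$ bridges. We deduce that any two thin positions of a link are joined by an isotopy whose width is at most quadratic in the width of the link.
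\end{abstract}

\maketitle

\section{Introduction}

Bridge position and Gabai's thin position \cite{Ga} both measure a link by the critical points of a height function. A basic problem is to understand how one such position can be changed into another. Birman \cite{Bi} proved that two bridge spheres of the same knot become isotopic after both have been perturbed enough times, where a perturbation adds a cancelling maximum and minimum. Her theorem does not say how many perturbations are needed. Every bridge sphere of the unknot is a perturbation of the standard one \cite{Ot}, but some knots have unperturbed bridge spheres with arbitrarily many bridges \cite{JKOT}. Johnson and Tomova \cite{JT} showed that exchanging the two sides of an $n$-bridge sphere can require $2n$ bridges. The analogous question for Heegaard splittings is the stabilization problem. There Rubinstein and Scharlemann \cite{RS} gave a linear upper bound for non-Haken manifolds, and a preprint of Johnson \cite{Jo2} gives one in general. Those arguments add genus, which is not allowed for bridge spheres. We know of no published upper bound for bridge spheres that depends only on their bridge numbers.

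The difficulty is already visible in Tomova's work on cut-disks \cite{Tom}. Moving critical points past a disk that the link punctures tends to create new critical points in the piercing strands. Tomova controls this for one puncture and a vertical disk. When two arbitrary positions are compared, one meets disks with many punctures and many folds, and straightening such a disk can cost the product of the two numbers. In this paper we avoid straightening altogether. We will show that two bridge spheres with $p$ and $q$ bridges have a common perturbation with at most $C(p+q)$ bridges, where $C$ is independent of the link (Theorem \ref{thm:main}). By \cite{JT} this is the correct order of growth.

Following \cite{RS,KS,Jo1}, we study the two height functions $f$ and $g$ together. They factor through a $2$-complex $X$, and foliations of $X$ by trees lift to foliations of $S^3$ by spheres. Whether the leaves are trees turns out to be a local question, by a form of the Morse theory of Bestvina and Brady \cite{BB}. The obvious way to pass from $f$ to $g$ is to use $g$ below a rising level of $g$ and $f$ above it, but this produces leaves of positive genus. The new idea is to use $\pm g$ below that level, with the sign read off from the tree of level sets of $f$. With these signs the terms that produce genus cancel exactly, and each monotone arc of the link gains only a bounded number of critical points (Proposition \ref{prop:hybrid}).

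\section{Preliminaries}

Links may have any number of components and may be split. We will also work with pairs $(M,\tau)$, where $M$ is $S^3$ with finitely many open balls removed and $\tau$ is a properly embedded $1$-manifold. A {\em bridge sphere} for $(M,\tau)$ cuts it into two compression bodies containing trivial arcs. One side is always designated as the lower side. Isotopies of bridge spheres are transverse to $\tau$ and respect the sides. The result of a perturbation depends only on the component of $\tau$ that is perturbed, since the new pair of critical points can be slid along that component. A {\em common perturbation} of two bridge spheres is obtained from each of them by a possibly empty sequence of perturbations.

\begin{defin}
A {\em sweep} of $(M,\tau)$ is a Morse function $h$ on $M$ that is locally constant on $\bdd M$, has no critical points on $\tau\cup\bdd M$, restricts to a Morse function on $\tau$, and whose regular levels are unions of spheres.
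\end{defin}

Using a gradient-like vector field tangent to $\tau$, lower the critical points of index $0$ and $1$ and the minima of $\tau$ below all the other critical points. The level between the two groups is a bridge surface $\Sigma(h)$. This is the usual amalgamation \cite{Sch} of the multiple bridge surface \cite{HS} defined by $h$. The levels of $h$ are spheres and every sphere in $M$ separates, so no $1$-handle joins a component of a sublevel set to itself. Hence $\Sigma(h)$ is a sphere. For a link it has one bridge for each minimum of $h|_\tau$. We use three standard facts.

\medskip
{\bf Fact 1:} The sphere $\Sigma(h)$ is determined by any gradient-like vector field for $h$. In particular it depends only on the co-oriented foliation by components of level sets. It is not affected by a small change in this foliation away from the critical points of $h$ and $h|_\tau$.

\medskip
{\bf Fact 2:} If $M$ is cut along level spheres, then $\Sigma(h)$ is determined by the bridge spheres of the pieces. Perturbing one of these perturbs $\Sigma(h)$.

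\medskip
{\bf Fact 3:} Two bridge spheres for $(M,\tau)$ that have the same components of $\bdd M$ on their lower sides have a common perturbation.

\medskip
Fact 3 is the qualitative stable equivalence theorem; compare \cite{Bi,Zu}. The two spheres are isotopic in $M$, and a generic isotopy of $\tau$ relative to a fixed sweep changes the bridge sphere only by perturbations and their inverses. We will apply it only to a finite list of pairs.

\section{Notation and some definitions}\label{sec:notation}

Fix a link $L\subset S^3$ with components $L_i$ and two bridge spheres $F$ and $G$. Let $p_i$ and $q_i$ be their numbers of bridges on $L_i$. Choose sweeps $f$ and $g$ with $\Sigma(f)=F$ and $\Sigma(g)=G$, each having only two critical points in $S^3$, its {\em poles}. The letter $C$ denotes a constant that is independent of $L$, $F$ and $G$ and may change from line to line. A constant $C_m$ may also depend on $m$.

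\begin{defin}
Let $\lambda$ be a positive integer. A bridge sphere for $L$ is {\em $\lambda$-small} if it has at most $\lambda(p_i+q_i)$ bridges on each $L_i$. Two bridge spheres are {\em $\lambda$-equivalent} if they have a $\lambda$-small common perturbation.
\end{defin}

Two $\lambda$-small spheres are $\lambda$-equivalent exactly when they become isotopic after being perturbed to have $\lambda(p_i+q_i)$ bridges on each $L_i$. So this relation is transitive.

After a small perturbation $(f,g):S^3\to\Rrr^2$ is a stable map and $L$ is in general position with respect to it. Let $X$ be the space of components of its fibers and let $\pi:S^3\to X$ be the quotient map. We regard $f$ and $g$ as functions on $X$. The space $X$ is simply connected, since $\pi$ has connected fibers. The regular levels of $f$ in $X$ are trees, because they are Reeb graphs of functions on spheres. The same is true for $g$.

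We recall the structure of $X$ from \cite{Le}; see also \cite{KS}. Away from the image of the singular set, $X$ is a surface immersed by $(f,g)$, and $\pi$ is a circle bundle. One sheet ends along a definite fold, and three sheets meet along an indefinite fold. There are finitely many exceptional points, each having one of finitely many local models. We give $X$ a cell structure with the following properties. The faces incident to an edge are called its {\em pages}.

\begin{enumerate}
\item[(X1)] An edge is {\em free}, {\em plain} or {\em triple} according as it has one, two or three pages. Along an edge $\pi$ is a product, and the preimage of a small cross-section is a disk, an annulus or a pair of pants respectively.
\item[(X2)] The set $\pi(L)$ is a union of plain edges, with one strand of $L$ over each.
\item[(X3)] Both $f$ and $g$ are strictly monotone on every edge. Each closed face is a polygon embedded by $(f,g)$, and each of $f$ and $g$ has just one local maximum and one local minimum on its boundary.
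\item[(X4)] Near a vertex, the map $\pi$, the cells and the strands of $L$ belong to a finite list of topological types that is independent of $L$, $F$ and $G$.
\end{enumerate}

To obtain this structure start with the graph formed by $\pi(L)$ and the images of the folds. Its vertices are the exceptional points, the crossings, and the critical points of $f$ or $g$ along its curves. The arcs of the levels of $f$ and $g$ that leave a vertex divide each corner at that vertex into sectors. Into each sector bounded by two such arcs, draw an arc on which both functions are monotone, and continue it until it meets the graph drawn so far. This adds boundedly many edges at each vertex. Afterwards every corner, including those at the new vertices, contains at most one level arc of $f$ and at most one of $g$. By the Poincar\'e--Hopf formula, the Euler characteristic of a complementary region is half the number of corners at which $f$ has an extremum on it. This number is positive, so the region is a disk and the number is two. The same holds for $g$, and (X3) follows.

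The lower pole of $g$ is a vertex $o$ on a definite fold. Fix a point $r$ on a free edge at $o$, so close to $o$ that $g(r)$ is less than the value of $g$ at every other vertex. By general position we may also assume the following.

\begin{enumerate}
\item[(X5)] The vertices and $r$ have distinct values of $f$. Only finitely many levels of $g$ contain a vertex, or contain a point of an edge that has the same value of $f$ as a vertex, as $r$, or as a point of another edge in that level. Each of these levels contains only one such coincidence.
\end{enumerate}

\section{Lifting foliations of $X$ to sweeps}

\begin{defin}
A {\em field} is a co-oriented singular foliation of $X$, smooth on each face away from the vertices, that is given locally by the levels of a function $u$ with the following properties.
\begin{enumerate}
\item Near each vertex $u$ is one of $\pm f$, $\pm g$. This is the {\em germ} at the vertex.
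\item In the interior of a face the only critical points of $u$ are nondegenerate saddles.
\item Along an edge $u$ is monotone except at finitely many {\em turning points}. At a turning point it has a nondegenerate extremum along the edge and a nonzero derivative into each page.
\item A page on which a turning point is a local extremum of $u$ is called its {\em cap}. Every turning point has exactly one cap, except that on a free edge it may have none. In that case we say that its cap is $\infty$.
\end{enumerate}
\end{defin}

We call the vertices, turning points and saddles the {\em special points}. A neighborhood of a point $x\in X$ is the cone on a graph. The parts of this graph where $u>u(x)$ and $u<u(x)$ are the {\em ascending} and {\em descending graphs} at $x$. For a field they are always forests. At a vertex they embed in nearby levels of $f$ or $g$. At a turning point a cycle would require two caps. At all other points the claim is clear.

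\begin{lemma}\label{lem:integrate}
Every field is the foliation by components of the levels of a function $u:X\to\Rrr$. The levels of $u$ are forests, and its sublevel sets have trivial first homology. This remains true if at one point we allow any conical singularity whose ascending and descending graphs are forests.
\end{lemma}

\begin{proof}
Triangulate $X$ so that the special points are vertices, the edges are transverse to the leaves, and each triangle is foliated as by a linear function. The co-orientation directs the edges. We claim that there is no directed cycle.

Otherwise, as $X$ is simply connected, we can choose a directed cycle and a van Kampen diagram for it with the fewest possible triangles. The diagram is then a disk in which no two adjacent triangles are folded onto each other. In each triangle assign the angle $180^\circ$ to the middle corner and $0$ to the other two corners. Every boundary vertex has total angle at least $180^\circ$, because one boundary edge enters it and the other leaves it. By the Gauss--Bonnet formula some interior vertex has total angle less than $360^\circ$. It has an even number of middle corners, hence none, so it is a source or a sink. The triangles around it give a closed path without backtracking in an ascending or descending graph. This is a contradiction.

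The claim holds for all such triangulations, so no closed curve is positively transverse to the leaves. If a nonsingular path in a leaf met an edge of the triangulation twice, we could tilt it to obtain such a curve. Hence the leaves are compact and the leaf space is a finite directed graph. This graph is a tree because $X$ is simply connected. Any function on it that increases along the directed edges gives $u$.

As we pass a special point, the sublevel set changes by coning off the descending graph. Up to homotopy this adds only $0$-cells or $1$-cells. Therefore $H_2(X)=0$, and $H_1$ of each sublevel set injects into $H_1(X)=0$. The same applies to superlevel sets. By the Mayer--Vietoris sequence every level has $H_1=0$.
\end{proof}

Given a field, we smooth $u\circ\pi$ to a Morse function on $S^3$. It is already smooth near the fibers over the vertices. Over a monotone part of an edge it has nonzero derivative in the direction of the edge, and we smooth it keeping this property. Over a turning point on a plain edge no critical point is needed. Over a turning point on a free or triple edge we use $\pm x^2+k$, where $x$ is the coordinate along the edge and $k$ is a Morse function on the disk or the pair of pants with one critical point. In the triple case the critical level of $k$ separates the cuff over the cap from the other two cuffs. Finally, over a saddle there is a circle of critical points, which we perturb to two points of indices $1$ and $2$.

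The preimage of a regular level tree is made of disks, annuli and pairs of pants glued along a tree, so it is a sphere. The only other regular levels lie between the two critical points over a saddle. There two such spheres are joined by a tube, and they are distinct because sublevel sets have $H_1=0$. Thus we have constructed a sweep. Its critical points on $L$ come from the germs and from the turning points on $\pi(L)$. Its bridge sphere can be read off from the field. Indeed, cut $S^3$ along the preimages of levels that separate the special points. Each region is a compression body with trivial arcs, or has the standard form just described over a saddle.

We now record a field by finite data. A {\em marking} assigns a germ to each vertex, and to each edge a {\em word}, which is a sequence of turning points with specified caps. We require the length of the word to be even exactly when the germs at the two ends direct the edge in the same way. The {\em shape} of a marking consists of its germs and the lengths of its words.

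We will use formal sums of faces, in which $\infty$ is set equal to $0$. Write $\pg e$ for the sum of the pages of an edge $e$. Let $k(a)$ be the number of corners of the face $a$ at which the germ has an extremum on $a$. This number does not depend on the signs of the germs. Define integers $s(a)$ by
\begin{equation}\label{eq:index}
2\sum_a s(a)\,a=\sum_a\big(k(a)-2\big)\,a+\sum_{z}\big(2\,\mathrm{cap}(z)-\pg{e_z}\big),
\end{equation}
where $z$ runs over the turning points and $e_z$ is the edge containing $z$. Thus a turning point contributes $\frac12$ to its cap and $-\frac12$ to the other pages. By the Poincar\'e--Hopf formula, a field with this marking has $s(a)$ saddles in $a$.

\begin{defin}
A {\em state} is a marking with $s(a)\geq0$ for every face $a$.
\end{defin}

\begin{lemma}\label{lem:state}
Every state $\sigma$ is the marking of a field. All fields with this marking give the same bridge sphere $\Sigma(\sigma)$.
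\end{lemma}

\begin{proof}
The marking determines a foliation near the $1$-skeleton, uniquely up to sliding the turning points along their edges and deforming the leaves through ones transverse to the edges. A co-oriented foliation of a face is the same thing as a direction field. The given boundary values extend over $a$ with $s(a)$ saddles, because the indices agree.

Take two extensions. After an isotopy they agree near the saddles, and the angle between them lifts to a real function that vanishes near $\bdd a$. Near each saddle this function is a multiple of $2\pi$, which we make zero by twisting around the saddle. Scaling the function to zero now gives a homotopy between the two extensions.

Isotopies of $X$ that preserve the cells and are supported away from the vertices lift to isotopies of $(S^3,L)$. During the homotopies every foliation is a field, so it gives a sweep by Lemma \ref{lem:integrate}. The bridge sphere is locally constant by Fact 1.
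\end{proof}

We call states small or equivalent when their bridge spheres are. The marking with germ $f$ at every vertex and no turning points is a state $\sigma_f$ with $\Sigma(\sigma_f)=F$. Similarly we have $\sigma_g$ with $\Sigma(\sigma_g)=G$.

\section{Changing a field near one point}

Let $x$ be a vertex, or a point of an edge that is not a turning point, and let $N$ be a conical neighborhood of $x$. The faces at $x$ divide $N$ into corners, which are half-disks if $x$ lies on an edge. Without changing the state of a field, we may slide into $N$ the turning points nearest to $x$ on each edge, as well as any saddles of the faces at $x$. For a corner $a$ put
$$\rho(a)=\rho_0(a)+2s_N(a)-c_N(a)+d_N(a).$$
Here $\rho_0(a)\in\{0,1\}$ is the number of level arcs leaving $x$ in the corner, and $s_N(a)$ is the number of saddles in it. Among the turning points in $N$ on the sides of the corner, $c_N(a)$ have the corner as their cap and $d_N(a)$ do not.

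\begin{lemma}\label{lem:local}
Suppose two fields have the same germs, turning points, caps and numbers of saddles outside $N$, and each has at most $m$ special points in $N$. Then they have the same numbers $\rho(a)$. If $\rho(a)\geq1$ for every corner and one of the fields is $\lambda$-small, then the two are $C_m\lambda$-equivalent.
\end{lemma}

\begin{proof}
By \eqref{eq:index}, twice the number of saddles of $a$ outside $N$ is $1-\rho(a)$ plus a quantity that depends only on the marking outside $N$. This proves the first statement. It also shows that there is a foliation with the same data outside $N$ that is conical in $N$, with $\rho(a)$ level arcs leaving $x$ in the corner $a$. Every corner contains such an arc, so the ascending and descending graphs at $x$ are forests. By Lemma \ref{lem:integrate} this foliation is given by a function $u$. We may assume that $u(x)=0$ and that $u$ is nonzero at all other special points.

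Let $R$ be the component of $u^{-1}[-\eta,\eta]$ containing $x$, for small $\eta$. The level of $x$ is a forest. So $R$ is the union of a small box $B$ around $x$ and one product $(\text{tree})\times[-\eta,\eta]$ for each level arc at $x$. Therefore $\pi^{-1}(R)$ is obtained from $\pi^{-1}(B)$ by attaching boundedly many $2$-handles $D^2\times[-\eta,\eta]$. The link meets each $2$-handle in a braid, and the total number of strands of $L_i$ in $\pi^{-1}(R)$ is at most $C_m\lambda(p_i+q_i)$.

By Lemma \ref{lem:state} we may realize each of the two given states by changing this foliation only in the interior of $B$, using one fixed picture for each possible arrangement of special points. The boundary of $R$ consists of leaves of both fields. Thus the two sweeps agree outside $\pi^{-1}(R)$, and both restrict to sweeps of $\pi^{-1}(R)$.

Replace the braid in each $2$-handle by a single arc $\{0\}\times[-\eta,\eta]$, and keep the strands of $L$ over $B$. Call the resulting tangle $\tau$. By (X4), the pair $(\pi^{-1}(R),\tau)$ together with its two bridge spheres belongs to a finite list that depends only on $m$. By Fact 3 the two spheres have a common perturbation, and finiteness shows that we need at most $C_m$ perturbations.

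Now put each braid back inside a thin tube around its arc. A bridge sphere for $\tau$ meets the tubes in meridian disks, so it is a bridge sphere for the original tangle. A perturbation of an arc of $\tau$ becomes one perturbation of each strand in its tube. The lemma follows from Fact 2.
\end{proof}

\section{Moving saddles from face to face}

In this section we show that states whose shapes are nearly the same are equivalent. We begin with two moves on an edge $e$. In both, $\infty$ behaves as a face with an unlimited supply of saddles.

\medskip
{\bf Inserting a pair.} Insert anywhere in the word of $e$ two adjacent turning points with the same cap $a$. This raises $s(a)$ by one and lowers $s$ by one on every other page. Suppose each of the other pages has a saddle. Let $N$ contain these saddles before the move, and the new pair and the new saddle after it. Then $\rho=1$ on $a$ and $\rho=3$ on the other pages, so Lemma \ref{lem:local} applies.

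\medskip
{\bf Changing a cap.} Change the cap of one turning point from $a$ to $b$. This lowers $s(a)$ by one, raises $s(b)$ by one, and does not affect a third page. Suppose $a$ has a saddle. Let $N$ contain the turning point and the saddle that is moved. Then $\rho=2$ on every page, and again Lemma \ref{lem:local} applies.

\begin{lemma}\label{lem:supply}
For each face $a$ there is a list of pairs, at most one on each edge, whose insertion raises $s(a)$ by one and leaves $s$ unchanged on all other faces. Inserting these pairs, at any positions, into a $\lambda$-small state gives a $(\lambda+2)$-small state that is $C\lambda$-equivalent to it.
\end{lemma}

\begin{proof}
Cut a generic level tree of $f$ at a point of $a$ and keep one of the two halves. Its other ends lie on free edges. On each edge that it crosses insert a pair whose cap is the page leading towards the cut point. Do this in order, starting from the free edges. Each insertion uses the saddles produced by the previous ones and produces one in the next face, so we pass only through states. A level of $f$ meets $L_i$ at most $2p_i$ times, and each pair on $\pi(L_i)$ adds one bridge.
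\end{proof}

\begin{lemma}\label{lem:shape}
Two $\lambda$-small states of the same shape are $C\lambda$-equivalent.
\end{lemma}

\begin{proof}
Match the turning points of the two states in order along each edge. Form a directed graph on the faces and $\infty$, with an arrow $a\to b$ for each turning point whose cap must change from $a$ to $b$. At a face $a$ the number of outgoing arrows minus the number of incoming arrows is the drop in $s(a)$. So it is at most the number of saddles that $a$ has in the first state.

We can therefore divide the arrows into directed cycles and directed paths, so that each path starts at $\infty$ or at a saddle of its own. Along a path, change the caps in order; this carries the saddle along. For a cycle, first add a saddle to one of its faces by Lemma \ref{lem:supply}, then carry it around the cycle, and finally remove the added pairs by the same lemma. Every state that occurs is $(\lambda+2)$-small.
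\end{proof}

\begin{prop}\label{prop:near}
Let $\sigma$ and $\sigma'$ be $\lambda$-small states whose words have length at most $m$. Suppose their shapes agree except at $m$ or fewer vertices and on the edges at these vertices. Then $\sigma$ and $\sigma'$ are $C_m\lambda$-equivalent.
\end{prop}

\begin{proof}
{\bf Case 1:} The two markings, including their caps, agree except at one vertex $v$ and on the edges at $v$.

Let $s$ and $s'$ be their saddle numbers. These differ only on the faces at $v$, and by at most $C_m$. Use Lemma \ref{lem:supply} to add $m+1$ saddles to each face at $v$, in the same way for both states. On an edge at $v$, put the new pairs at the end away from $v$. Let $N$ contain $v$, the old turning points of the edges at $v$, and all but $\min\{s(a),s'(a)\}$ of the saddles in each face $a$ at $v$. The two fields have the same data outside $N$ and at most $C_m$ special points in $N$. In every corner $\rho\geq2(m+1)-2m>0$. So Lemma \ref{lem:local} applies.

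{\bf Case 2:} The general case.

Change the germs of $\sigma$ to those of $\sigma'$ at the exceptional vertices, one vertex at a time. At each step change the words on the edges at that vertex as well. If the other end of an edge is still to be treated, use any word of length at most one and of the correct parity. Otherwise use the word of $\sigma'$. This gives a sequence of markings from $\sigma$ to a marking $\sigma''$ with the same shape as $\sigma'$.

These markings need not be states. However, $s$ changes only on the faces at the exceptional vertices, and by at most $C_m$. Add enough saddles to these faces by inserting the same pairs from Lemma \ref{lem:supply} into $\sigma'$ and into every marking of the sequence. At most $C_m$ applications of that lemma are needed. All the markings are now $(\lambda+C_m)$-small states with words of length at most $C_m$. Consecutive ones are related by Case 1, and the enlarged $\sigma''$ is related to the enlarged $\sigma'$ by Lemma \ref{lem:shape}. Finally, Lemma \ref{lem:supply} relates the enlarged $\sigma$ and $\sigma'$ to the original ones.
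\end{proof}

\section{Joining $f$ to $g$ along a level sphere}

Let $t>g(r)$ be a level that is not one of the exceptional levels in (X5). Put $W=g^{-1}(-\infty,t]$ and $\Gamma=g^{-1}(t)$, both regarded as subsets of $X$. The points where $\Gamma$ crosses edges will be called {\em nodes}. If $\Gamma$ meets a face, it does so in one arc joining two nodes, and $f$ is strictly monotone on this arc. A node is {\em positive} if $f$ and $g$ increase in the same direction along its edge, and {\em negative} otherwise. In this section the words above and below always refer to $f$.

A {\em piece} is a component of a level of $f|_W$. The space $T$ of pieces is the Reeb graph of $f$ on $\pi^{-1}(W)$, which is a ball or all of $S^3$. Hence $T$ is a tree. Its vertices are the pieces containing a node, the poles of $f$ that lie in $W$, and the piece containing $r$, which we call the {\em root}. For a piece $Q$ that contains no node, let $\bdd Q$ be the sum of the faces in which $Q$ meets $\Gamma$. Since $f$ has no critical points in $S^3$ other than its poles, $\bdd Q$ is constant along each edge of $T$.

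Give an edge of $T$ the sign $\eee=+1$ if $f$ increases as we move along it away from the root, and $\eee=-1$ otherwise. This gives a sign to every vertex of $X$ in $W$. A pole of $f$ takes the sign of the edge of $T$ at it.

Consider a positive node $x$ on an edge $e$. The part of $e$ in $W$ lies below $x$. Just below $x$ there is a single piece $P_x$ near $x$. It crosses $e$, and we call it the {\em stem}. Call a page $a$ of $e$ a {\em branch page} if its arc of $\Gamma$ rises from $x$. Near $x$ the stem ends on $\Gamma$ in each page that is not a branch page. Just above $x$ the stem has broken into one piece $P_a$ for each branch page $a$, and $P_a$ ends on $\Gamma$ in $a$. These pieces are the {\em branches}; they are distinct because $P_x$ is a tree. At a negative node we make the same definitions with above and below exchanged. In either case, if $A_x$ is the sum of the branch pages, then
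\begin{equation}\label{eq:node}
\bdd P_x-\sum_a\bdd P_a=\pg e-2A_x .
\end{equation}
We say that $x$ is {\em reversed} if the path in $T$ from $x$ to the root starts along a branch. We denote that branch by $P_{a_0}$.

Finally, let $Q$ be a piece that contains no node or vertex, and choose one end of the tree $Q$. The {\em wall} along $Q$ directed towards this end consists of one turning point on each edge that $Q$ meets. Its cap is the page leading towards the chosen end. If that end lies on a free edge, the cap there is $\infty$. A face that $Q$ crosses from one edge to another is the cap at exactly one of the two. So the contribution of the wall to the right side of \eqref{eq:index} is
\begin{equation}\label{eq:wall}
\begin{cases}
2a-\bdd Q&\text{if the chosen end lies on $\Gamma$ in the face $a$,}\\
-\bdd Q&\text{if the chosen end lies on a free edge.}
\end{cases}
\end{equation}

\begin{defin}
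The marking $\sigma_t$ has germ $\eee g$ at each vertex in $W$ and germ $f$ at every other vertex. Its turning points are the following.
\begin{enumerate}
\item A wall along the root, directed towards $r$.
\item At each reversed node, one turning point with cap $a_0$.
\item At each reversed node, a wall along each branch $P_a$ with $a\neq a_0$, directed towards its end in $a$.
\end{enumerate}
\end{defin}

\begin{prop}\label{prop:hybrid}
The marking $\sigma_t$ is a $3$-small state whose words have length at most two.
\end{prop}

\begin{proof}
We first list the signs near a node $x$. They follow from the direction in which the root lies.
\begin{itemize}
\item If $x$ is positive and not reversed, the stem and all branches have sign $+1$.
\item If $x$ is positive and reversed, the stem and $P_{a_0}$ have sign $-1$, and the other branches have sign $+1$.
\item If $x$ is negative and not reversed, the stem and all branches have sign $-1$.
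\item If $x$ is negative and reversed, the stem and $P_{a_0}$ have sign $+1$, and the other branches have sign $-1$.
\end{itemize}

{\bf Step 1:} The words have the correct parities.

The list shows that along an arc in $W$ on which $f$ is monotone, the sign changes exactly when the arc crosses a wall. Such an arc embeds in $T$, so its distance from the root first decreases and then increases. Hence the sign changes at most once. The part of an edge just inside $W$ at a node lies in the stem. By the list, $\eee g$ and $f$ direct this part in opposite ways exactly when the node is reversed. So $\sigma_t$ is a marking, and its words have length at most two.

{\bf Step 2:} $s(a)=0$ for every face $a$.

We begin with the first sum in \eqref{eq:index}. A face that misses $\Gamma$ has $k(a)=2$. Suppose $\Gamma$ crosses $a$ in an arc with upper node $x$ and lower node $x'$. Of the two extrema of $g$ on $a$, exactly one lies in $W$. The maximum of $f$ on $a$ lies outside $W$ exactly when $x$ is positive, and the minimum lies outside $W$ exactly when $x'$ is negative. So $k(a)-2$ receives $+1$ from $x$ if $x$ is positive, $-1$ from $x'$ if $x'$ is positive, and nothing else. Therefore each positive node contributes $\pg e-2A_x$ to the first sum. By \eqref{eq:node} this equals
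$$\bdd P_x-\sum_a\bdd P_a .$$
By \eqref{eq:wall} and \eqref{eq:node}, the turning point and the walls that belong to a reversed node contribute
$$(2a_0-\pg e)+\sum_{a\neq a_0}(2a-\bdd P_a)=\bdd P_{a_0}-\bdd P_x$$
to the second sum. In the four cases of the list, the total contribution of a node is thus
$$\bdd P_x-\sum_a\bdd P_a,\qquad-\sum_{a\neq a_0}\bdd P_a,\qquad0,\qquad\bdd P_{a_0}-\bdd P_x$$
respectively. In each case this is
\begin{equation}\label{eq:flux}
\sum_{Q\text{ below},\ \eee(Q)=+1}\bdd Q\ -\sum_{Q\text{ above},\ \eee(Q)=+1}\bdd Q ,
\end{equation}
where $Q$ runs over the edges of $T$ at the node.

The wall along the root also contributes \eqref{eq:flux}, since the edge of $T$ above the root has sign $+1$ and the edge below it has sign $-1$. At a pole of $f$ the expression \eqref{eq:flux} vanishes, because $\bdd Q=0$ there. So the right side of \eqref{eq:index} is the sum of \eqref{eq:flux} over all vertices of $T$. Each edge of sign $+1$ appears in this sum twice, with opposite coefficients. Hence the sum is zero.

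{\bf Step 3:} $\sigma_t$ is $3$-small.

The germs give at most $2p_i+2q_i$ critical points on $L_i$, and the nodes give at most $2q_i$. The critical points of $f$ and the points over $\Gamma$ cut $L_i$ into at most $2p_i+2q_i$ arcs. By Step 1 each of these arcs crosses at most one wall. So $L_i$ has at most $4p_i+6q_i$ critical points, and therefore at most $2p_i+3q_i$ bridges.
\end{proof}

\section{Common perturbations of bridge spheres}

\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. Let $L\subset S^3$ be a link, and let $F$ and $G$ be bridge spheres for $L$ with $p$ and $q$ bridges, each with a chosen lower side. Then $F$ and $G$ have a common perturbation with at most $C(p+q)$ bridges. More precisely, it can be chosen to have at most $C(p_i+q_i)$ bridges on each component $L_i$.
\end{theorem}

\begin{proof}
We will find a sequence of $3$-small states from $\sigma_f$ to $\sigma_g$, all with words of length at most two. Consecutive shapes will agree except at a universally bounded number of vertices and on the edges at them. The theorem then follows from Proposition \ref{prop:near} and the transitivity of $\lambda$-equivalence.

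For $t$ slightly larger than $g(r)$, the only vertex in $W$ is $o$. So the shapes of $\sigma_t$ and $\sigma_f$ differ only at $o$ and on its edges.

Now let $t$ increase. By Step 1 of Proposition \ref{prop:hybrid}, the shape of $\sigma_t$ is determined by the set of vertices in $W$, their signs, and the signs of the stems. Let $w$ be a vertex in $W$, or a node that we follow as $t$ varies. Suppose that at some value of $t$ the point $w$ is not involved in a coincidence of (X5). Then the pieces near $w$ vary continuously for nearby values of $t$. A path in the interior of $W$ from $r$ to these pieces persists, so the direction of the root does not change. Hence the sign attached to $w$ is locally constant. It follows that the shape changes only at the finitely many exceptional levels. By (X4) and (X5), at each of them it changes only at boundedly many vertices and on the edges at them.

When $t$ exceeds the maximum of $g$ we have $W=X$, and there are no nodes. The state $\sigma_t$ then has germ $g$ where $f>f(r)$, germ $-g$ where $f<f(r)$, and a single wall along the level $f(r)$. Make the same definition with $f(r)$ replaced by any smaller level $c$ of $f$ that contains no vertex, directing the wall towards any of its ends. All these ends lie on free edges, so by \eqref{eq:wall} we again have $s=0$. The resulting state is $3$-small, since the wall meets $L_i$ at most $2p_i$ times. As $c$ decreases the shape changes at one vertex at a time. When $c$ is below the minimum of $f$ we have reached $\sigma_g$.
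\end{proof}

\begin{cor}\label{cor:isotopy}
Suppose two isotopic links in $S^3$ are in Morse position with respect to the standard height function, with $p$ and $q$ maxima. Then they are joined by an isotopy during which the number of maxima never exceeds $C(p+q)$.
\end{cor}

\begin{proof}
Raising the maxima above the minima puts both links in bridge position without adding critical points. Use an ambient isotopy to regard the two bridge spheres as belonging to one link, and apply Theorem \ref{thm:main}. A perturbation is realized by an isotopy that adds one maximum. Two links in bridge position with equivalent bridge spheres are isotopic through bridge positions; see \cite{Bi,Ho}.
\end{proof}

\begin{cor}
Two Morse positions of a link, each of width at most $w$, are joined by an isotopy through positions of width at most $2C^2w^2$. In particular this holds for any two thin positions, with $w$ the width of the link.
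\end{cor}

\begin{proof}
A position with $b$ maxima has width at least $2b$ and at most $2b^2$. So $p+q\leq w$ in Corollary \ref{cor:isotopy}, and the bound follows.
\end{proof}

\begin{cor}
Suppose two plats on $2p$ and $2q$ strands represent the same knot. After both are stabilized to $2C(p+q)$ strands, their braids lie in the same double coset of the Hilden subgroup.
\end{cor}

\begin{proof}
We may take $C$ to be an integer. Stabilizing a plat perturbs its bridge sphere, and the double cosets correspond to bridge positions up to isotopy through bridge positions \cite{Bi,Ho}. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{rmk}
By \cite{JT}, an $n$-bridge sphere and the same sphere with its sides exchanged may have no common perturbation with fewer than $2n$ bridges. So Theorem \ref{thm:main} is optimal up to the value of $C$, and $C\geq1$. Our constant comes from the finite list in Lemma \ref{lem:local}, and we have not computed it. We do not know whether $p+q$ bridges always suffice.
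\end{rmk}

\end{document}
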